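# Optimal rates in stochastic homogenization of convex fully nonlinear elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $F(D^2u^\varepsilon,x/\varepsilon)=f$, where $F$ is uniformly elliptic, convex in the Hessian, and a local function of i.i.d. variables. The best known rate of homogenization was $\varepsilon^\alpha$ for a small unspecified $\alpha>0$. For every such operator, including nonsmooth Bellman operators, we prove the optimal corrector estimate at almost every Hessian. If $F$ is smooth in the Hessian, we prove that the effective operator is $C^\infty$ and that the Dirichlet problem homogenizes at the optimal rate $\varepsilon$ for $d\ge3$, and at rate $\varepsilon^{1-\eta}$ for every $\eta>0$ when $d=2$. The proof applies the Green function mass iteration of Armstrong, Fehrman and Lin to the linearized equation.

## 1. Introduction

### Setting

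Let $d\ge2$, let $\mathbb S$ be the symmetric $d\times d$ matrices, and write $M:N=\operatorname{tr}(MN)$. Let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be i.i.d., with shifts $T_z$. We consider a measurable function $F(M,x)=F(M,x,\omega)$ satisfying the following for every $\omega$.

* **(A1)** $F(\cdot,x)$ is convex, and $\lambda\operatorname{tr}N\le F(M+N,x)-F(M,x)\le\Lambda\operatorname{tr}N$ for $N\ge0$, where $\lambda>0$.
* **(A2)** $|F(0,x)|\le K$ and $|F(M,x)-F(M,y)|\le K(1+|M|)|x-y|$.
* **(A3)** $F(M,x+z,\omega)=F(M,x,T_z\omega)$, and $F(\cdot,x,\omega)$ depends only on the $\omega_z$ with $|z-x|<\ell$.

This covers Bellman operators $\sup_i\,(a^i(x):M+f^i(x))$. Concave operators are covered by passing to $-F(-M,x)$. For some results we also assume:

* **(S)** $F$ is $C^\infty$ in $M$, and for each $k\ge1$ there is $K_k$ with $\|D^k_MF(M,\cdot)\|_{C^{0,1}(\mathbb R^d)}\le K_k(1+|M|)^{K_k}$.

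An example is the finite sum $\log\sum_i\exp(a^i(x):M+f^i(x))$.

There is a deterministic uniformly elliptic operator $\bar F$ such that the solutions of
$$F(D^2u^\varepsilon,x/\varepsilon)=f=\bar F(D^2\bar u)\ \text{ in }U,\qquad u^\varepsilon=\bar u=g\ \text{ on }\partial U\tag{1}$$
satisfy $u^\varepsilon\to\bar u$. For $M\in\mathbb S$ and $R\ge1$, the *approximate corrector* $\phi_R=\phi_{R,M}$ is the unique bounded solution of
$$R^{-2}\phi_R=F(M+D^2\phi_R,x)\quad\text{in }\mathbb R^d.\tag{2}$$
We write
$$h_R=R^{-2}\phi_R,\qquad H_R=M+D^2\phi_R .$$
The error in the cell problem is $h_R-\bar F(M)$. Its natural size is
$$\mathcal E(R)=\begin{cases}R^{-d/2},&d=2,3,\\ R^{-2}\log^{1/2}(1+R),&d=4,\\ R^{-2},&d\ge5.\end{cases}$$

### Previous results

For nonlinear equations, homogenization is due to Caffarelli, Souganidis and Wang [CSW]. Caffarelli and Souganidis [CS] obtained the rate $\exp(-c\sqrt{|\log\varepsilon|})$. Armstrong and Smart [AS] obtained $\varepsilon^\alpha$ for a small $\alpha(d,\lambda,\Lambda)>0$. These results do not need convexity. To my knowledge, [AS] has remained the best rate even for smooth convex $F$.

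Optimal rates were known for *linear* equations. Armstrong and Lin [AL] proved the bound $\mathcal E(R)$, with an extra logarithm when $d=2$. On the lattice, Guo and Tran [GT] proved the Dirichlet rate $\varepsilon$, up to logarithms when $d=2$. Guo, Sprekeler and Tran [GST] improved this using a reflection symmetry that we do not assume.

For nonlinear equations, sharp rates were known in periodic media [KL] and in divergence form [FN]. Higher regularity of the effective operator in random media was known in divergence form [AFK].

### New results

Write $Q_r=[-r,r]^d$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\mathbb P)}$. If $\bar F$ is differentiable at $M$, set
$$\sigma_M(t)=t^{-1}\sup_{|N|\le t}\big|\bar F(M+N)-\bar F(M)-D\bar F(M):N\big|.$$

**Theorem 1.** *Assume (A1)–(A3). Let $|M|\le A$, $p<\infty$ and $R\ge1$.*

*(a) With $C=C(d,\lambda,\Lambda,K,\ell,A,p)$,*
$$\big\|\,\|h_R-\bar F(M)\|_{C^1(Q_1)}\big\|_p\le CR^{-1}.$$

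*(b) Suppose that $\bar F$ is differentiable at $M$ and that $\sigma_M(t)\le Lt^\beta$ for $t\le1$, where $\beta\in(0,1]$. Then, with $C$ depending also on $L,\beta$,*
$$\big\|\,\|h_R-\bar F(M)\|_{C^1(Q_1)}\big\|_p\le C\,\mathcal E(R).\tag{3}$$
*The hypothesis of (b) holds for Lebesgue-almost every $M$.*

**Theorem 2.** *Assume also (S). Then $\bar F\in C^\infty(\mathbb S)$, and (3) holds for every $M$, uniformly on bounded sets.*

**Theorem 3.** *Assume (A1)–(A3) and (S). Let $U$ be a smooth bounded domain and $f,g\in C^\infty(\overline U)$. For every $p<\infty$ and $\eta>0$ there is $C$ such that, for all $\varepsilon\in(0,1]$, the solutions of (1) satisfy*
$$\Big\|\sup_U|u^\varepsilon-\bar u|\Big\|_p\le\begin{cases}C\varepsilon,&d\ge3,\\ C\varepsilon^{1-\eta},&d=2.\end{cases}$$

**Sharpness.** Take $F=\operatorname{tr}M+\sum_z\omega_z\zeta(x-z)$, with fair signs $\omega_z$ and a nonzero smooth bump $\zeta\ge0$. Let $G_R$ be the fundamental solution of $R^{-2}-\Delta$. The variance of $h_R(0)$ is $R^{-4}\sum_z(G_R*\zeta)(z)^2\asymp\mathcal E(R)^2$, so (3) cannot be improved. The rate $\varepsilon$ cannot be improved even for periodic linear operators [GTY], which satisfy our assumptions.

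**Limitations.** We do not treat nonconvex $F$, and we do not remove $\eta$ when $d=2$. For nonsmooth $F$ and $d\ge3$, we obtain only (a) on a null set of matrices $M$. The constants in Theorems 2 and 3 depend on the law of $F$ in a nonexplicit way.

### The method

Armstrong, Fehrman and Lin [AFL] study linear equations with a finite range of dependence. Their key observation is that a nondivergence equation does not conserve the mass of its Green function, while the homogenized equation does. Any algebraic rate of homogenization therefore makes the relative changes of mass from scale to scale summable. This gives sharp Green function bounds. The limiting mass is the invariant density $m$, and the effective matrix is the average of $ma$.

We apply this idea to the linearization of $F$ around the corrector. Its coefficients depend on the whole environment and may be discontinuous, so neither [AFL] nor [AS] applies to it. However, by convexity, difference quotients of *nonlinear* solutions are supersolutions of the *linearized* equation. This transfers the rate of [AS] to the linearization (Lemma 5). We then run the mass iteration in an elliptic form, with flux through spheres in place of mass (Proposition 6). Uniqueness of the invariant density shows that $\bar F\in C^1$, which we bootstrap to $C^\infty$.

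The combination of Green function bounds with concentration inequalities follows [GO, AL]. The regularity iterations follow [AvL, AS2].

## 2. Tools

A matrix, or matrix field, $b$ is *elliptic* if it is symmetric and $\lambda I\le b\le\Lambda I$. No regularity is implied. By (A1), each difference $F(N,x)-F(N',x)$ equals $b:(N-N')$ for some elliptic $b$, and all subgradients of $F(\cdot,x)$ are elliptic. We write $\operatorname{aff}(w;V)$ for the distance in $L^\infty(V)$ from $w$ to the affine functions.

A field is *stationary* if $f(x+z,\omega)=f(x,T_z\omega)$ for $z\in\mathbb Z^d$. We put $\langle f\rangle=\mathbb E\int_{[0,1]^d}f$, and let $\mathbb L^p$ be the space of stationary fields with norm $\langle|f|^p\rangle^{1/p}$. Throughout, $|M|\le A$, and constants may depend on $A$.

We use the comparison principle, Schauder theory [GiT], and the following estimates, also in rescaled form and on balls. The exponent $\gamma=\gamma(d,\lambda,\Lambda)\in(0,1)$ is fixed.

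**(E1)** (Krylov–Safonov; [CC, Ch. 4].) If $b:D^2w=f$ in $Q_2$ with $b$ elliptic, then $\|w\|_{C^\gamma(Q_1)}\le C\sup_{Q_2}(|w|+|f|)$.

**(E2)** (Evans–Krylov, Caffarelli; [CC, Chs. 6, 8].) Solutions of $F(D^2u,x)=f\in C^\gamma$ are locally $C^{2,\gamma}$, and
$$\|D^2u\|_{C^\gamma(Q_1)}\le C\big(1+\operatorname{aff}(u;Q_2)+\|f\|_{C^\gamma(Q_2)}\big).$$
If $F$ is independent of $x$, $P$ is a quadratic polynomial and $F(D^2u)=F(D^2P)$ in $Q_2$, then $\|u-P\|_{C^{2,\gamma}(Q_1)}\le C\sup_{Q_2}|u-P|$.

**(E3)** (The Alexandrov–Bakelman–Pucci estimate and its improvement [FS, E]; compare the dual form [AFL, Prop. A.1].) There is $q=q(d,\lambda,\Lambda)\in(1,d)$ with the following property. If $V\subset B_r$ is open, $w\in C^2(V)\cap C(\overline V)$, and $b:D^2w\ge-f$ with $b$ elliptic, then for $s\in\{q,d\}$,
$$\sup_Vw\le\sup_{\partial V}w+Cr^{2-d/s}\|f_+\|_{L^s(V)}.$$

**(E4)** (Lin [L]; [CC, Prop. 7.4].) There is $\epsilon_0(d,\lambda,\Lambda)\in(0,1)$ such that, under the hypothesis of (E1),
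$$\|D^2w\|_{L^{\epsilon_0}(Q_1)}\le C\big(\|w\|_{L^\infty(Q_2)}+\|f\|_{L^d(Q_2)}\big).$$

**Lemma 1.** *Let $b$ be elliptic and let $w\in C^2(\mathbb R^d)$ be bounded.*

*(a) If $R^{-2}w-b:D^2w\le f$, then $w(x)\le CR^{2-d/q}\|e^{-c|\cdot-x|/R}f\|_{L^q(\mathbb R^d)}$.*

*(b) Suppose that $w$ is random with a deterministic bound, and that $b:D^2w\ge\kappa-g$, where $\kappa$ is a deterministic constant and $g$ is stationary. Then $\kappa\le C\|g_+\|_{\mathbb L^d}$.*

*Proof.* (a) By scaling, take $R=1$. Let $k=\sqrt{2d\Lambda}$, fix $y$, and put $s=\sup_{B_k(y)}w_+$. The function $v=w-\frac s2(1+|\cdot-y|^2/k^2)$ is nonpositive on $\partial B_k(y)$, and $b:D^2v\ge-f$ where $v>0$. By (E3),
$$w_+(y)\le\tfrac12\sup_{B_k(y)}w_++C\|f\|_{L^q(B_k(y))}.$$
Multiply by $e^{-c|y-x|}$, where $e^{ck}=3/2$, and take the supremum over $y$. The first term on the right is absorbed.

(b) We may assume $\kappa>0$. Applying (E3) to $w-\kappa|x|^2/(2d\Lambda)$ in $B_r$ gives $\kappa r^2\le C\sup|w|+Cr\|g_+\|_{L^d(B_r)}$. Divide by $r^2$, take expectations, and let $r\to\infty$. ∎

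Let $\omega^z$ be $\omega$ with $\omega_z$ replaced by an independent copy. We need a one-sided moment inequality, in the spirit of [BBLM].

**Lemma 2.** *Let $Y(\omega)$ be bounded, and put $\mathcal V=\sum_z(Y(\omega)-Y(\omega^z))_+^2$. For $p\ge2$, $\|Y-\mathbb EY\|_p\le C_p\|\mathcal V^{1/2}\|_p$.*

*Proof.* We may assume that $Y$ has median zero. Then so does $Z=Y|Y|^{p/2-1}$, and hence $\mathbb EZ^2\le2\operatorname{Var}Z$. If $Y(\omega^z)<Y(\omega)$, then $|Y(\omega^z)|\le|Y|+\mathcal V^{1/2}$. The Efron–Stein inequality and the exchangeability of $(\omega,\omega^z)$ give
$$\mathbb E|Y|^p\le2\sum_z\mathbb E\,(Z(\omega)-Z(\omega^z))_+^2\le C_p\,\mathbb E\big[\mathcal V\,(|Y|+\mathcal V^{1/2})^{p-2}\big].$$
Young's inequality finishes the proof. ∎

## 3. The algebraic rate on all scales

Let $u_r[f,g]$ solve $F(D^2u,rx)=f$ in $B_1$ with $u=g$ on $\partial B_1$. Let $\bar u[f,g]$ solve the corresponding problem for $\bar F$. The main theorem of [AS] gives $\alpha_0>0$ such that, for fixed $f,g$ with $C^{0,1}$ norms at most $n$, where $n\ge1$,
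$$\mathbb P\Big[\sup_{B_1}|u_r[f,g]-\bar u[f,g]|\ge Cnr^{-\alpha_0}\Big]\le Ce^{-r}.\tag{4}$$
The linear dependence on $n$ follows by applying that theorem to $n^{-1}F(nM,x)$. Its assumption of unit range of dependence holds after an integer dilation.

**Lemma 3.** *There is $\alpha_1\in(0,1)$ such that, for each $A'\ge1$ and $r\ge1$, there is an event $\mathcal G_r$ of probability at least $1-C_{A'}e^{-r/2}$ on which*
$$\sup_{B_1}|u_r[f,g]-\bar u[f,g]|\le r^{-\alpha_1}\quad\text{whenever }\ \|f\|_{C^\gamma(B_1)},\ \|g\|_{C^\gamma(B_1)}\le A'.$$

*Proof.* Interpolate the data on a grid of mesh $s$, rounding the values to $s\mathbb Z$. This gives a family of at most $\exp(Cs^{-d-1})$ pairs, with $C^{0,1}$ norms at most $C/s$, which approximates all the data uniformly within $Cs^\gamma$. Both solution maps are Lipschitz in the uniform norm, by comparison.

Take $s=r^{-\kappa}$ with $\kappa=\min\{\alpha_0/2,1/(2d+2)\}$. By (4) and a union bound, all errors are at most $C(s^\gamma+s^{-1}r^{-\alpha_0})$ outside an event of probability $Ce^{-r/2}$. So $\alpha_1=\kappa\gamma/2$ works for large $r$. Bounded $r$ is covered by enlarging $C_{A'}$. ∎

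From now on, $A'$ is fixed and sufficiently large in terms of $A$ and the constants in (A1)–(A2).

**Lemma 4.** *The operator $\bar F$ is convex, and $h_R\to\bar F(M)$ in $\mathbb L^d$. There are $\alpha\in(0,\alpha_1]$ and random variables $X=X_{R,M}\ge1$, with each moment bounded uniformly in $R$ and $M$, such that:*

*(i) for every dyadic $r\in[X,R]$, the event $\mathcal G_r$ holds and*
$$\sup_{B_r}|h_R-\bar F(M)|\le r^{-\alpha},\qquad \operatorname{aff}(\phi_R;B_r)\le r^{2-\alpha};$$

*(ii) $\|H_R\|_{C^\gamma(Q_1)}\le CX^2$.*

*Proof.* Comparison with constants and (E1) give
$$|h_R|\le C,\qquad|h_R(x)-h_R(y)|\le C(|x-y|/R)^\gamma.\tag{5}$$
In Steps 1 and 2 we assume that $R$ is large.

*Step 1: the largest scale.* Let $\alpha=\frac14\min\{\gamma,\alpha_1\}$ and $t=R^{-\alpha}$. Let $r\in[R^{1/2},2R^{1/2})$ be dyadic. Let $\mathcal H$ be the event that $T_z\omega\in\mathcal G_r$ for all lattice points $|z|\le R^2$. Its complement has probability at most $Ce^{-c\sqrt R}$. We claim that
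$$\sup_{B_R}|h_R-\bar F(M)|\le t\quad\text{on }\mathcal H.\tag{6}$$

Suppose that $h_R(x_0)>\bar F(M)+t$ for some $x_0\in B_R$. Put $c_0=1/(8d\Lambda)$, and let $x_1$ maximize $\Phi=\phi_R-c_0t|\cdot-x_0|^2$. Then $h_R(x_1)\ge h_R(x_0)$ and $|x_1-x_0|\le CRt^{-1/2}$. Let $z$ be a lattice point nearest to $x_1$, so that $|z|\le R^2$. By (5), $h_R\ge\bar F(M)+t/2$ in $B_r(z)$. Hence
$$v=\Phi-\Phi(x_1)+c_0t\,(r^2-|\cdot-z|^2)$$
satisfies $F(M+D^2v,x)\ge\bar F(M)$ in $B_r(z)$, and $v\le0$ on the boundary.

Use Lemma 3 with $f=\bar F(M)$ and $g=\frac12x\cdot Mx$, for which $\bar u[f,g]=g$. Comparison gives $v\le r^{2-\alpha_1}$. This contradicts $v(x_1)\ge c_0t(r^2-d)$. The lower bound in (6) is symmetric.

By (5) and (6), $h_R\to\bar F(M)$ in $\mathbb L^d$. A convex combination of solutions of (2) is a supersolution for the corresponding combination of matrices. So $M\mapsto h_{R,M}(x)$ is convex, and therefore $\bar F$ is convex.

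*Step 2: smaller scales.* Let $X_0\ge1$ be the least dyadic number such that $\mathcal G_r$ holds for all dyadic $r\ge X_0$. It has all moments. Work on $\mathcal H$, and put $u=\frac12x\cdot Mx+\phi_R$. Let $r_j=\tau^jr_0$, where $r_0\in(R/2,R]$ is dyadic and $\tau$ is a small dyadic constant. As long as $r_j\ge C_2X_0$, we construct quadratic polynomials $P_j$ with
$$\bar F(D^2P_j)=\bar F(M),\qquad\sup_{B_{r_j}}|u-P_j|\le C_1r_j^{2-\alpha},\qquad|D^2P_j-M|\le CC_1\sum_{i<j}r_i^{-\alpha}.$$
By (6), we may start with $P_0=\frac12x\cdot Mx+R^2\bar F(M)$.

Given $P_j$, write $r=r_j$. If $C_2$ is large in terms of $C_1$, then $\operatorname{aff}(u;B_r)\le(A+2)r^2$. Subtract an affine function from $u$ and rescale $B_{r/2}$ to $B_1$. By (E1), the resulting function has $C^\gamma$ norm at most $A'$.

Let $\bar u$ solve $\bar F(D^2\bar u)=\bar F(M)$ in $B_{r/2}$, with $\bar u=u$ on the boundary. By (6) and $\mathcal G_{r/2}$, we have $|u-\bar u|\le Cr^{2-\alpha}$. Let $P_{j+1}$ be the second-order Taylor polynomial of $\bar u$ at $0$. Then (E2) gives
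$$|D^2P_{j+1}-D^2P_j|\le CC_1r^{-\alpha},\qquad\sup_{B_{\tau r}}|u-P_{j+1}|\le C(\tau^{2+\gamma}C_1+1)r^{2-\alpha}.$$
Choose $\tau$ with $C\tau^\gamma\le\frac12$, then $C_1\ge2C\tau^{-2}$, and then $C_2$. This closes the induction. It follows that $\operatorname{aff}(\phi_R;B_r)\le Cr^{2-\alpha}$ for all dyadic $r\in[C_2X_0,R]$.

*Step 3.* Halve $\alpha$ and enlarge $C_2$ to remove this last constant. Set $X=C_2X_0$ if $R$ is large and $\mathcal H$ holds, and $X=2R$ otherwise. The moments of $X$ are uniformly bounded, and (i) holds. Moreover, $\operatorname{aff}(\phi_R;Q_2)\le CX^2$: use (5) if $R\le CX$, and (i) otherwise. Now (ii) follows from (E2) and (5). ∎

## 4. The Green function of the linearized equation

In this section $\bar F$ is differentiable at $M$, and $\bar a=D\bar F(M)$. A *linearization* is any field $b$ such that $b(x)$ is a subgradient of $F(\cdot,x)$ at $H_R(x)$. That is,
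$$b(x):(N-H_R(x))\le F(N,x)-h_R(x)\qquad\text{for all }N\in\mathbb S.\tag{7}$$
Define
$$\theta(r)=\sigma_M(r^{-\alpha/2})+2r^{-\alpha/2}.$$
The next lemma says that subsolutions for $b$ obey a comparison principle against $\bar a$-harmonic functions, up to an error $\theta(r)$.

**Lemma 5.** *Let $b$ be a linearization, $r\in[X,R]$ dyadic, $V\subset B_1$ open, and $G\ge0$ a constant. Suppose that $w\in C^2(V)\cap C(\overline V)$ and $\varphi\in C^3(\overline B_1)$ satisfy*
$$b(rx):D^2w\ge-G,\qquad\bar a:D^2\varphi=0\qquad\text{in }V.$$
*Then*
$$\sup_V(w-\varphi)\le\sup_{\partial V}(w-\varphi)+C\theta(r)\|\varphi\|_{C^3(B_1)}+CG.$$

*Proof.* By homogeneity we may assume $\|\varphi\|_{C^3}=1$. Put
$$t=r^{-\alpha/2},\qquad g=\tfrac12x\cdot Mx+t\varphi,\qquad f=\bar F(D^2g).$$
Then $\bar u[f,g]=g$. Since $\mathcal G_r$ holds, $u_1=u_r[f,g]$ satisfies $|u_1-g|\le t^2$.

By Lemma 4(i), there is an affine function $l$ such that
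$$u_0(x)=\tfrac12x\cdot Mx+r^{-2}(\phi_R-l)(rx)$$
is within $t^2$ of $\frac12x\cdot Mx$ on $B_1$. Therefore $W=(u_1-u_0)/t$ satisfies $|W-\varphi|\le2t\le\theta(r)$. Since $D^2u_0(x)=H_R(rx)$, inequality (7) and Lemma 4(i) give
$$b(rx):D^2W\le\frac{\bar F(M+tD^2\varphi)-h_R(rx)}t\le\bar a:D^2\varphi+\theta(r).$$
Thus $b(rx):D^2(w-W)\ge-G-\theta(r)$ in $V$. Apply (E3). ∎

We now carry out the mass iteration.

**Proposition 6.** *Let $d\ge3$, and suppose $\sigma_M(t)\le Lt^\beta$ for $t\le1$. Let $b$ be a linearization. If $w\in C^2(\mathbb R^d)$ is bounded and $R^{-2}w-b:D^2w\le\mathbf 1_{B_\ell}$, then*
$$w(x)\le CX^d(1+|x|)^{2-d}e^{-c|x|/R}.$$

*Proof.* Let $\rho(x)=(\Lambda\,x\cdot\bar a^{-1}x)^{1/2}$. Then $|x|\le\rho(x)\le C|x|$, and $\rho^{2-d}$ is $\bar a$-harmonic away from $0$. Fix a constant $r_*$ with $\overline B_\ell\subset\{\rho<r_*\}$, and put
$$S(r)=\max_{\rho=r}w_+.$$
Since $\rho$ is convex and Lipschitz, $e^{-c\rho/R}$ is a supersolution for $R^{-2}-b:D^2$ away from $0$ when $c$ is small. The maximum principle for bounded functions gives
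$$S(r')\le e^{-c(r'-r)/R}S(r)\qquad(r'\ge r\ge r_*).\tag{8}$$

Let $r_0$ be the least dyadic number above $C_3X$, where $C_3\ge r_*$ is a large constant. If $R<4r_0$, then $w\le R^2$ and (8) give $w\le CR^2e^{-c|x|/R}$. Since $R\le CX$, this implies the claim with a smaller $c$.

Assume now that $R\ge4r_0$, and let $r_1\in(R/8,R/4]$ be dyadic. Define
$$\delta(r)=S(r)-S(2r)\ge0,\qquad\mu(r)=r^{d-2}\delta(r).$$
The quantity $\mu(r)$ is the mass seen at scale $r$. For the homogenized Green function it is constant.

*The mass is almost conserved.* Fix a dyadic $r\in[r_0,r_1]$. Apply Lemma 5 at scale $4r$, with $G=0$, to the function $w(4r\,\cdot)-S(4r)$ on
$$V=\{\tfrac14<\rho<1\}\cap\{w(4r\,\cdot)>0\}.$$
Use the test function
$$\varphi=\big(\delta(r)+\delta(2r)\big)\frac{\rho^{2-d}-1}{4^{d-2}-1},$$
cut off smoothly inside $\{\rho<\frac14\}$. On $\partial V$ we have $w(4r\,\cdot)-S(4r)\le\varphi$. On the two ellipsoids this follows from the definition of $S$, and elsewhere from $\varphi\ge0$. Evaluating on $\{\rho=\frac12\}$ gives
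$$\delta(2r)\le\Big(\frac1{2^{d-2}+1}+C\theta(4r)\Big)\big(\delta(r)+\delta(2r)\big).$$
Here $\theta(4r)\le Cr^{-\alpha\beta/2}$, which is small if $C_3$ is large. Rearranging,
$$\mu(2r)\le\big(1+Cr^{-\alpha\beta/2}\big)\mu(r).$$
The product of these factors over dyadic $r$ converges. Hence $\mu(r)\le C\mu(r_0)$ for all dyadic $r\in[r_0,r_1]$.

*The two end scales.* Where $w>0$ we have $b:D^2w\ge-1$. By (E3),
$$w\le S(2r_0)+Cr_0^2\quad\text{on }\{\rho\le2r_0\}.\tag{9}$$
So $\mu(r_0)\le CX^d$. At the other end, (8) gives $S(2r_1)\le e^{-c/8}S(r_1)$, and so $S(r_1)\le C\delta(r_1)$. Summing the increments $\delta$, we obtain
$$S(r)\le CX^dr^{2-d}\qquad\text{for dyadic }r\in[r_0,r_1].$$
This bound and (8) prove the claim on $\{\rho\ge r_0\}$. On $\{\rho\le r_0\}$, (9) gives $w\le CX^2$, which suffices. ∎

## 5. Proof of Theorem 1

Since $\bar F$ is convex and Lipschitz, Alexandrov's theorem gives the hypothesis of (b), with $\beta=1$, for almost every $M$. When $d=2$, (b) is contained in (a). Let $\kappa_R=R^{-1}$ in case (a), and $\kappa_R=\mathcal E(R)$ in case (b) with $d\ge3$.

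**Resampling.** Fix a linearization $b$ for the environment $\omega$, and set
$$w_z=\phi_R(\cdot,\omega)-\phi_R(\cdot,\omega^z),\qquad Z_z=C\Big(1+\sup_{B_\ell(z)}|H_R(\cdot,\omega^z)|\Big).$$
By Lemma 4(ii), each moment of $Z_z$ is bounded uniformly. The operators for $\omega$ and $\omega^z$ agree outside $B_\ell(z)$, and differ by at most $C(1+|N|)$ at the matrix $N$. Taking $N=H_R(\cdot,\omega^z)$ in (7) therefore gives
$$R^{-2}w_z-b:D^2w_z\le Z_z\mathbf 1_{B_\ell(z)}.\tag{10}$$
The field $b$ is the same for every $z$. Fix $x\in Q_1$ and put $\mathcal V=\sum_z(w_z(x))_+^2$.

**Fluctuations in case (a).** Let $t_z\ge0$ be finitely supported, with $\sum t_z^2\le1$. Then also $\sum t_z^d\le1$. Define $s<\infty$ by $1/s=1/q-1/d$. Apply Lemma 1(a) to $\sum t_zw_z$, and then use Hölder's inequality:
$$\sum_zt_zw_z(x)\le CR^{2-d/q}\Big(\sum_zt_z^qZ_z^qe^{-c|z|/R}\Big)^{1/q}\le CR^{2-d/q}\Big(\sum_zZ_z^se^{-c|z|/R}\Big)^{1/s}.$$
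The supremum of the left side over $(t_z)$ is $\mathcal V^{1/2}$. Hence, for $p\ge s$,
$$\|\mathcal V^{1/2}\|_p\le CR^{2-d/q+d/s}=CR.$$

**Fluctuations in case (b).** Proposition 6, translated to $z$, and (10) give
$$w_z(x)\le CZ_z\,X(T_z\omega)^d\,(1+|z|)^{2-d}e^{-c|z|/R}.$$
By the Minkowski and Hölder inequalities, for $p\ge2$,
$$\|\mathcal V^{1/2}\|_p^2\le C\sum_z(1+|z|)^{4-2d}e^{-c|z|/R}\le CR^4\mathcal E(R)^2.$$

In both cases, Lemma 2 yields $\|h_R(x)-\mathbb Eh_R(x)\|_p\le C\kappa_R$. The function $\mathbb E\phi_R$ is periodic and has bounded Hessian by Lemma 4(ii). Its oscillation is therefore at most $C$. Since $R^{-2}\le C\kappa_R$, we obtain
$$\|h_R-\langle h_R\rangle\|_{\mathbb L^p}\le C\kappa_R.\tag{11}$$

**The mean.** For $R'\ge1$ there is an elliptic field $b'$ with
$$b':D^2(\phi_R-\phi_{R'})=\big(\langle h_R\rangle-\bar F(M)\big)+\big(h_R-\langle h_R\rangle\big)-\big(h_{R'}-\bar F(M)\big).$$
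Apply Lemma 1(b) to $\pm(\phi_R-\phi_{R'})$ and let $R'\to\infty$. By (11) and Lemma 4, $|\langle h_R\rangle-\bar F(M)|\le C\kappa_R$. Hence $\|h_R-\bar F(M)\|_{\mathbb L^p}\le C\kappa_R$.

Finally, use the inequality
$$\|v\|_{C^1(Q_1)}\le C\big(\|v\|_{L^1(Q_1)}+\|D^2v\|_{L^\infty(Q_1)}\big)$$
with $v=h_R-\bar F(M)$. Since $D^2v=R^{-2}(H_R-M)$, Lemma 4(ii) completes the proof. ∎

## 6. The invariant density and differentiability of $\bar F$

From now on we assume (S), and write $DF$ for $D_MF$.

**Lemma 7.** *For each $M$ there is a stationary field $H$ such that $H_{R,M'}\to H$ in every $\mathbb L^p$, $p<\infty$, as $R\to\infty$ and $M'\to M$. The norm $\|H\|_{C^\gamma(Q_1)}$ has all moments.*

*Proof.* The bounded function $w=\phi_{R,M}-\phi_{R',M'}$ satisfies
$$b:D^2w=h_{R,M}-h_{R',M'}-b:(M-M')$$
for some elliptic $b$. Apply (E4) on $Q_{2r}$, raise it to the power $\epsilon_0$, take expectations, and let $r\to\infty$. With Theorem 1(a), this gives
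$$\big\langle|H_{R,M}-H_{R',M'}|^{\epsilon_0}\big\rangle^{1/\epsilon_0}\le C\big(1/R+1/R'+|M-M'|\big).$$
So the fields converge in measure. Lemma 4(ii) upgrades this to convergence in $\mathbb L^p$. It also gives the Hölder bound, by Fatou's lemma and the Arzelà–Ascoli theorem. ∎

Put $a=DF(H,\cdot)$. It is stationary and elliptic, and $\|a\|_{C^\gamma(Q_1)}$ has all moments.

Call a stationary field $\psi$ a *test field* if $\|\psi\|_{C^2(\mathbb R^d)}$ has a deterministic bound. Let $d'=d/(d-1)$. An *invariant density* for a measurable stationary elliptic field $b$ is a nonnegative $m\in\mathbb L^{d'}$ with $\langle m\rangle=1$ and $\langle m\,b:D^2\psi\rangle=0$ for all test fields.

The next lemma is essentially due to Papanicolaou and Varadhan [PV]. We include a proof because $a$ need not be uniformly continuous.

**Lemma 8.** *Every such $b$ has an invariant density with $\|m\|_{\mathbb L^{d'}}\le C(d,\lambda,\Lambda)$. The invariant density of $a$ is unique.*

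*Proof.* Let $g=\kappa+b:D^2\psi$, with $\kappa$ constant and $\psi$ a test field. Lemma 1(b), applied to $-\psi$, gives $\kappa\le C\|g_+\|_{\mathbb L^d}$. So $g\mapsto\kappa$ is a well-defined linear functional. By Hahn–Banach it extends to $\mathbb L^d$ with the same upper bound. The field $m$ representing the extension has the required properties.

For uniqueness, let $\nu$ be the difference of two invariant densities of $a$, and suppose $\nu\ne0$. Since $\langle\nu\rangle=0$, both $\nu_+$ and $\nu_-$ are nonzero. Let $f_n$ be spatial mollifications of $\mathbf 1_{\{\nu>0\}}$, converging to it almost everywhere. Let $\psi_n$ be the bounded solution of
$$\psi_n-a:D^2\psi_n=f_n.$$
It is the increasing limit of the solutions with zero boundary data on large balls. It is unique by Lemma 1(a), hence stationary, and $0\le\psi_n\le1$.

The constant in the interior Schauder estimate is polynomial in the Hölder norm of the coefficients, by scaling. So $D^2\psi_n\in\mathbb L^d$. Mollifications of $\psi_n$ are test fields, and passing to the limit gives $\langle\nu\psi_n\rangle=\langle\nu f_n\rangle$.

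By ergodicity, the set $\{x:\nu(x)>0\}$ almost surely has positive measure. The Dirichlet Green function of $1-a:D^2$ in a ball is positive, so $\liminf_n\psi_n>0$ almost everywhere. Fatou's lemma now gives
$$\langle\nu_+\rangle=\lim_n\langle\nu\psi_n\rangle\le\langle\nu_+\rangle-\big\langle\nu_-\liminf_n\psi_n\big\rangle<\langle\nu_+\rangle,$$
a contradiction. ∎

**Proposition 9.** *We have $\bar F\in C^1(\mathbb S)$ and $D\bar F(M)=\langle ma\rangle$, where $m$ is the invariant density of $a$.*

*Proof.* Fix $N\in\mathbb S$. For small $t\ne0$, let $R=t^{-2}$ and
$$b_t=\int_0^1DF\big(sH_{R,M+tN}+(1-s)H_{R,M},\cdot\big)\,ds.$$
Subtracting the two corrector equations gives
$$b_t:\big(tN+D^2(\phi_{R,M+tN}-\phi_{R,M})\big)=h_{R,M+tN}-h_{R,M}.$$
The correctors are test fields, by (5) and (E2). Average this identity against the density $m_t$ of $b_t$ given by Lemma 8. By Theorem 1(a),
$$t\,\langle m_tb_t\rangle:N=\bar F(M+tN)-\bar F(M)+O(t^2).$$

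By Lemma 7, $b_t\to a$ in $\mathbb L^d$ as $t\to0$. Every weak limit point of $m_t$ in $\mathbb L^{d'}$ is therefore an invariant density of $a$, and so equals $m$. Thus the derivative of $\bar F$ at $M$ in the direction $N$ is $\langle ma\rangle:N$. A convex function whose directional derivatives are linear at every point is $C^1$. ∎

In particular, Lemma 5 now applies at every $M$, and $\theta(r)\to0$ as $r\to\infty$, uniformly for $|M|\le A$.

## 7. Proof of Theorem 2

For a family of stationary fields $f=f_{R,M}$, write $f\prec R^\kappa$ if, for all $A,p<\infty$ and $\eta>0$,
$$\big\|\,\|f_{R,M}\|_{C^\gamma(Q_1)}\big\|_p\le C_{A,p,\eta}R^{\kappa+\eta}\qquad(R\ge1,\ |M|\le A).$$
These bounds can be multiplied. They also imply the same bounds for $\sup_{Q_{CR}}|f|$: estimate the maximum over unit cubes by an $\ell^p$ sum, with $p$ large.

Let $a_R=DF(H_R,\cdot)$, which is the unique linearization. By Lemma 4(ii) and (S), we have $H_R\prec1$ and $D^kF(H_R,\cdot)\prec1$ for every $k\ge1$.

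Knowing only that $\theta(r)\to0$ already gives a Schauder estimate with an arbitrarily small loss of exponent.

**Lemma 10.** *Let $w=w_{R,M}$ be stationary $C^2$ fields satisfying*
$$b:D^2w=g,\qquad b_2:D^2w\le g\le b_1:D^2w,$$
*where $b\prec1$ is elliptic and $b_1,b_2\in\{a_R,a_{2R}\}$. If $R^{-2}w\prec R^\kappa$ and $g\prec R^\kappa$, then $D^2w\prec R^\kappa$.*

*Proof.* Fix $\eta>0$. Put $X=\max\{X_{R,M},X_{2R,M}\}$, $G=\sup_{Q_{2R}}|g|$ and $E(r)=r^{-2}\operatorname{aff}(w;B_r)$. For dyadic $r\in[X,R]$, let $l$ be the best affine approximation of $w$ on $B_r$. Assuming, as we may, that $E(r)+G>0$, set
$$v(x)=\frac{(w-l)(rx)}{r^2(E(r)+G)},\qquad G'=\frac G{E(r)+G}.$$
Then $|v|\le1$ in $B_1$, and $\|v\|_{C^\gamma(B_{3/4})}\le C$ by (E1).

Mollify $v$ at a scale $s<1/4$. Let $\varphi$ be the $\bar a$-harmonic function in $B_{1/2}$ whose boundary values are this mollification. Then $|v-\varphi|\le Cs^\gamma$ on $\partial B_{1/2}$. By the global Schauder estimate, $\varphi$ has an extension with $\|\varphi\|_{C^3(B_1)}\le Cs^{-4}$. Apply Lemma 5 to $v$ with $b_1$, and to $-v$ with $b_2$. This gives
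$$\sup_{B_{1/2}}|v-\varphi|\le C\big(s^\gamma+\theta(r)s^{-4}+G'\big).$$
Also $|D^2\varphi|\le C_0$ in $B_{1/4}$, with $C_0$ independent of $s$. Hence, for $\tau\le1/4$,
$$E(\tau r)\le\Big[C_0+C\tau^{-2}\big(s^\gamma+\theta(r)s^{-4}\big)\Big](E(r)+G)+C\tau^{-2}G.$$
Choose a dyadic $\tau$ with $2C_0\le\tau^{-\eta}$, and then choose $s$ small. Since $\theta(r)\to0$, we obtain
$$E(\tau r)\le\tau^{-\eta}E(r)+C_\eta G\qquad\text{for dyadic }r\in[C_\eta X,R].$$
Iterating down to a scale comparable to $X$ yields
$$\operatorname{aff}(w;Q_2)\le C_\eta X^2R^\eta\Big(R^{-2}\sup_{Q_{2R}}|w|+G\Big).$$
This bound is trivially true if $R\le C_\eta X$. Finally, the interior Schauder estimate gives
$$\|D^2w\|_{C^\gamma(Q_1)}\le C\big(1+\|b\|_{C^\gamma(Q_2)}\big)^C\big(\operatorname{aff}(w;Q_2)+\|g\|_{C^\gamma(Q_2)}\big).$$
Take moments, and recall that $\eta$ is arbitrary. ∎

For fixed $R$, the map $M\mapsto\phi_{R,M}\in C^{2,\gamma}(\mathbb R^d)$ is smooth, with local bounds independent of $\omega$. This follows from (S) and the implicit function theorem, because $R^{-2}-a_R:D^2$ is an isomorphism from $C^{2,\gamma}(\mathbb R^d)$ to $C^\gamma(\mathbb R^d)$. Put
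$$\chi_R=\phi_R-R^2\bar F(M)=R^2\big(h_R-\bar F(M)\big).$$

**Proposition 11.** *Suppose that $h_R-\bar F\prec R^{-\nu}$ for some $\nu>0$. Then $\bar F\in C^\infty$, and for every $k\ge0$,*
$$D_M^k(h_R-\bar F)\prec R^{-\nu},\qquad D_M^k(H_R-H_{2R})\prec R^{-\nu}.\tag{12}$$

*Proof.* We first show by induction that
$$D_M^kh_R\prec1,\qquad D_M^kH_R\prec1.\tag{13}$$
The case $k=0$ is known. Let $w$ be a partial derivative of $\phi_R$ in $M$ of order $k\ge1$. Differentiating (2) gives
$$R^{-2}w-a_R:D^2w=f.$$
If $k=1$, then $f$ is a component of $a_R$. If $k\ge2$, it is a sum of products of the fields $D^jF(H_R,\cdot)$ with $M$-derivatives of $H_R$ of order less than $k$. In both cases $f\prec1$.

Lemma 1(a), applied to $\pm w$, gives
$$\sup_{Q_2}R^{-2}|w|\le CR^{-d/q}\|e^{-c|\cdot|/R}f\|_{L^q(\mathbb R^d)}.$$
Minkowski's inequality and (E1) then give $R^{-2}w\prec1$. Lemma 10, with $b=b_1=b_2=a_R$, gives $D^2w\prec1$. This proves (13).

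Next take $w=\chi_R-\chi_{2R}$ and $g=h_R-h_{2R}$. By hypothesis, $R^{-2}w\prec R^{-\nu}$ and $g\prec R^{-\nu}$. We have $b:D^2w=g$, where
$$b=\int_0^1DF\big(sH_R+(1-s)H_{2R},\cdot\big)\,ds\prec1.$$
Convexity gives $a_{2R}:D^2w\le g\le a_R:D^2w$. By Lemma 10, $H_R-H_{2R}\prec R^{-\nu}$.

Now let $e(M)$ be either $h_R-h_{2R}$ or $H_R-H_{2R}$, measured in the norm of $L^p(\mathbb P;C^\gamma(Q_1))$. Taylor's formula in $M$ gives, for $n>k$ and $0<t\le1$,
$$\sup_{|M|\le A}\|D_M^ke\|\le C_n\sup_{|M|\le A+1}\big(t^{-k}\|e\|+t^{n-k}\|D_M^ne\|\big).$$
Take $t=R^{-\nu/n}$. By (13), the right side is at most $CR^{-\nu+k\nu/n+\eta}$. Since $n$ is arbitrary, $D_M^ke\prec R^{-\nu}$.

Consequently, the series
$$h_R-\bar F=\sum_{j\ge0}\big(h_{2^jR}-h_{2^{j+1}R}\big)$$
converges in this norm together with all its $M$-derivatives, locally uniformly in $M$. Hence $\bar F$ is smooth, and (12) holds. ∎

*Proof of Theorem 2.* By Theorem 1(a), Proposition 11 applies with $\nu=1$. So $\bar F\in C^\infty$, and $\sigma_M(t)\le C_At$ for $|M|\le A$ and $t\le1$. Theorem 1(b) now gives (3), uniformly for $|M|\le A$. ∎

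Applying Proposition 11 once more, we conclude that **(12) holds with $\nu=\min\{d/2,2\}$**.

## 8. Proof of Theorem 3

The operator $\bar F$ is smooth, convex and uniformly elliptic. The global Evans–Krylov theorem and Schauder theory therefore give $\bar u\in C^\infty(\overline U)$ [GiT, Ch. 17]. Put $M(x)=D^2\bar u(x)$, $A=\sup_U|M|$, $R=1/\varepsilon$ and $\nu=\min\{d/2,2\}$. We may assume $\eta<1/2$.

**Bounds on the corrector.** By (12) and the Sobolev embedding in the variable $M$, the quantity
$$Y=\sup_{|M|\le A}\ \sup_{y\in\varepsilon^{-1}\overline U}\ \sum_{k=0}^2\varepsilon^2|D_M^k\chi_{R,M}(y)|$$
satisfies
$$\|Y\|_p\le C\varepsilon^{\nu-\eta}.\tag{14}$$

We also need the mixed derivative $\nabla D_M\chi_R$. For $r\ge1$, let $w=D_M(\chi_r-\chi_{2r})$. By (12), $w\prec r^{2-\nu}$ and $D^2w\prec r^{-\nu}$. The elementary inequality
$$\sup_{Q_1}|\nabla w|\le C\Big(r^{-1}\sup_{Q_{2r}}|w|+r\sup_{Q_{2r}}|D^2w|\Big)$$
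and stationarity give $\|\nabla w(y)\|_p\le Cr^{1-\nu+\eta}$ for every $y$. Sum over $r=R/2,R/4,\dots$, stopping at a scale in $[1,2)$, where the corrector and its derivatives are bounded. Since $\nu\ge3/2$ when $d\ge3$, we get
$$\sup_{|M|\le A}\sup_y\|\nabla D_M\chi_{R,M}(y)\|_p\le\begin{cases}C,&d\ge3,\\ CR^\eta,&d=2.\end{cases}\tag{15}$$

**The two-scale expansion.** Define
$$v(x)=\bar u(x)+\varepsilon^2\chi_{R,M(x)}(x/\varepsilon),\qquad J(x)=\big|(\nabla D_M\chi_{R,M(x)})(x/\varepsilon)\big|.$$
The chain rule gives
$$\big|D^2v(x)-H_{R,M(x)}(x/\varepsilon)\big|\le C\big(\varepsilon J(x)+Y\big).$$
By (2) and the equation $\bar F(M(x))=f(x)$,
$$F\big(H_{R,M(x)}(x/\varepsilon),x/\varepsilon\big)=f(x)+\varepsilon^2\chi_{R,M(x)}(x/\varepsilon).$$
Hence $|F(D^2v,x/\varepsilon)-f|\le C(\varepsilon J+Y)$ in $U$. Also $|v-\bar u|\le Y$ on $\overline U$. Applying (E3) to $\pm(u^\varepsilon-v)$ gives
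$$\sup_U|u^\varepsilon-\bar u|\le CY+C\varepsilon\|J\|_{L^d(U)}.$$
For $p\ge d$, Minkowski's inequality gives $\big\|\,\|J\|_{L^d(U)}\big\|_p\le C\sup_x\|J(x)\|_p$. Since $M(x)$ is deterministic, (15) bounds the right side. Together with (14), this gives $C\varepsilon$ for $d\ge3$ and $C\varepsilon^{1-\eta}$ for $d=2$. ∎
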